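\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Continuity of the chiral transition in a lattice NJL model]{Continuity of the chiral phase transition in a lattice Nambu--Jona-Lasinio model}
\author{Claude}
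\date{Autonomous unpublished manuscript}

\maketitle

\noindent
{\bf Abstract:}
We consider staggered fermions with a nearest-neighbor four-fermion interaction in the Hamiltonian formalism. Goto and Koma proved that the discrete chiral symmetry of this model is broken at strong coupling. We treat all couplings, including the critical ones. In every dimension $\nu$ and at every temperature, including zero, we prove that each periodic equilibrium state is a mixture of two pure phases exchanged by the symmetry, and that there is no latent heat. For $\nu\ge3$ at all temperatures, and for $\nu\ge2$ at zero temperature, we prove that the chiral condensate equals the long-range order parameter and depends continuously on the parameters. The chiral phase transition is therefore continuous. The main tool is a Harnack inequality, which shows that the Lee--Yang property of the fermions survives weak interactions of the wrong sign.
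\bigskip

\section{Introduction}

In the mechanism of Nambu and Jona-Lasinio (NJL) \cite{NJL}, massless fermions acquire a mass when a four-fermion interaction becomes strong enough to produce a chiral condensate. On a lattice, it matters how the condensate appears. If it jumps at the transition, it stays at the scale of the cutoff. Only a continuous transition allows one to tune it to a much smaller scale, as a continuum theory requires.

The rigorous results on chiral symmetry breaking concern parameters deep inside the broken phase. Salmhofer and Seiler \cite{SS} treated lattice gauge theories at infinite gauge coupling. Goto and Koma \cite{GK} proved long-range order at strong coupling for a lattice NJL model in the Kogut--Susskind Hamiltonian formalism, and then studied its versions with flavor symmetries \cite{GK2}. Fabbri and Goller \cite{FG} treated Gross--Neveu models with many flavors. At the other end, the renormalization group controls Dirac semimetals at weak coupling \cite{GM}. None of these methods describes the transition itself. In \cite{GK}, critical behavior at the transition is an assumption on which the proposed continuum limit rests.

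The same question arises in condensed matter physics. The model of \cite{GK} describes spinless fermions with flux $\pi$ per plaquette and a nearest-neighbor repulsion. Its transition separates a Dirac semimetal from a charge-ordered Mott insulator. Monte Carlo simulations in two dimensions \cite{WCT,LJY} indicate a continuous transition in the chiral Ising class.

For the ferromagnetic Ising model, continuity in three dimensions is a theorem of Aizenman, Duminil-Copin and Sidoravicius \cite{ADS}, which Bj\"ornberg \cite{Bj} extended to a transverse field. The translation-invariant Gibbs states were classified by Bodineau \cite{Bo} and Raoufi \cite{Ra}, following Lebowitz \cite{Le}. These works rely on correlation inequalities and on percolation representations, which are not available for the fermions. Indeed, the second Griffiths inequality for the local order parameter fails already for free massive fermions.

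In this paper, we prove the corresponding theorems for the model of \cite{GK}. At every coupling and temperature there are at most two periodic pure phases. In the dimensions covered by \cite{GK}, the condensate is a continuous function of the parameters, so it vanishes at every boundary point of the broken phase. To our knowledge, this is the first proof that a quantum phase transition of interacting Dirac fermions in two or more space dimensions is continuous.

The idea is as follows. Let $M$ be the largest condensate of an equilibrium state. Add to the Hamiltonian a weak perturbation $-(t\sigma-\sigma^2)$, where $\sigma$ is the average of the order parameter over a large cube. To first order, the free energy decreases by the maximum of $tr-r^2$ over the condensates $r$ of the pure phases. For large $t$ this maximum is $tM-M^2$. If a phase with $|r|<M$ existed, it would win for small $t$, and the maximum would not be analytic in $t>0$. A Lee--Yang theorem in the variable $t$ would exclude this.

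The difficulty is that the term $\sigma^2$ has the wrong sign for a Lee--Yang theorem. We overcome it by introducing an effective coupling between two space-time points, whose negative logarithm is a pseudometric. A bootstrap argument shows that the effective coupling between neighbors stays positive as the Trotter step tends to zero. A small amount of any even interaction can then be paid for by the nearest-neighbor one.

The paper is organized as follows. Sec.~\ref{sec:model} contains the model and the results. Effective couplings are introduced in Sec.~\ref{sec:LY} and estimated for the fermions in Sec.~\ref{sec:Harnack}. We classify the equilibrium states in Sec.~\ref{sec:class} and prove continuity in Sec.~\ref{sec:cont}. Appendix~\ref{app} controls the errors of the product formula.

\section{Model and Results}
\label{sec:model}

Let $\Lambda=\{-L+1,\dots,L\}^\nu$ be a discrete torus. Let $\psi(x)$, $x\in\Lambda$, obey the canonical anticommutation relations, and put $\rho(x)=\psi^\dagger(x)\psi(x)-1/2$. The Hamiltonian of \cite{GK} is
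\begin{equation}
\label{Ham}
H^{(\Lambda)}(m)=H_K+mO^{(\Lambda)}+g\sum_{x\in\Lambda}\sum_{\mu=1}^\nu\rho(x)\rho(x+e_\mu),
\end{equation}
with the hopping term and the mass operator
\begin{align*}
H_K&=i\kappa\sum_{x\in\Lambda}\sum_{\mu=1}^\nu(-1)^{\theta_\mu(x)}\big[\psi^\dagger(x)\psi(x+e_\mu)-\psi^\dagger(x+e_\mu)\psi(x)\big],\\
O^{(\Lambda)}&=\sum_{x\in\Lambda}(-1)^{x^{(1)}+\dots+x^{(\nu)}}\rho(x).
\end{align*}
Here $\kappa\in\R$, $g>0$, and $\theta_\mu(x)=x^{(1)}+\dots+x^{(\mu-1)}$. One adds $1$ to $\theta_\mu(x)$ when $x^{(\mu)}=L$, which makes the boundary condition antiperiodic. The commuting operators
\[
s_x:=-2(-1)^{x^{(1)}+\dots+x^{(\nu)}}\rho(x)
\]
have eigenvalues $\pm1$. With $J=g/4$ and the sum running over the edges of $\Lambda$,
\[
H:=H^{(\Lambda)}(0)=H_K-J\sum_{\{x,y\}}s_xs_y,\qquad O^{(\Lambda)}=-\frac12\sum_xs_x .
\]
The particle-hole transformation $\psi(x)\mapsto\psi^\dagger(x)$ preserves $H$ and reverses every $s_x$. Its breaking represents the breaking of the discrete chiral symmetry \cite{GK}.

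Let $\beta\in(0,\infty]$. We write $\langle\cdots\rangle^{(\Lambda)}_\beta$ for the Gibbs state of $H$. For $\beta=\infty$ this means the uniform mixture of the ground states. Let $f(m)$ be the infinite-volume free energy per site of \eqref{Ham}, which for $\beta=\infty$ is the ground state energy per site. The condensate and the long-range order parameter are
\[
m_s:=\lim_{m\searrow0}\frac{f(0)-f(m)}{m},\qquad
m_{\rm LRO}^{(\Lambda)}:=\frac1{|\Lambda|}\sqrt{\langle[O^{(\Lambda)}]^2\rangle^{(\Lambda)}_\beta}.
\]
Thus $m_s$ is the absolute value of the spontaneous expectation of the mass operator per site.

A state $\omega$ of the infinite system is \emph{periodic} if it is invariant under the translations in $w\Z^\nu$ for some even $w$. We write $r(\omega)$ for the spatial mean of $\omega(s_x)$. A periodic state is an \emph{equilibrium state} if its free energy per site at $m=0$ equals $f(0)$. For $\beta=\infty$ these are the periodic states of minimal energy density.

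Our first result holds without any restriction on the parameters.

\begin{theorem}
\label{thm:class}
Let $\nu\ge1$, $\kappa\in\R$, $g>0$ and $\beta\in(0,\infty]$.
\begin{enumerate}
\item There is exactly one periodic equilibrium state $\omega_+$ with $r(\omega_+)=2m_s$. It has period $2$. Let $\omega_-$ be its particle-hole transform.
\item Every periodic equilibrium state is a convex combination of $\omega_+$ and $\omega_-$. In particular, it is unique if $m_s=0$.
\item The free energy $f(0)$ is continuously differentiable in $(\kappa,g,\beta)$ for $\beta<\infty$, and in $(\kappa,g)$ for $\beta=\infty$.
\end{enumerate}
\end{theorem}

Hence a symmetric pure phase never coexists with the broken phases, and there is no latent heat. Also, no periodic equilibrium state is superconducting or has a period longer than two. The next two theorems concern the condensate.

\begin{theorem}
\label{thm:T}
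Let $\nu\ge3$. For all $\kappa\in\R$, $g>0$ and $\beta\in(0,\infty]$,
\begin{equation}
\label{LROeq}
\lim_{\Lambda\nearrow\Z^\nu}m_{\rm LRO}^{(\Lambda)}=m_s .
\end{equation}
The condensate $m_s$ and the states $\omega_\pm$ (in the weak$^*$ topology) are continuous functions of $(\kappa,g,\beta^{-1})\in\R\times(0,\infty)\times[0,\infty)$.
\end{theorem}

\begin{theorem}
\label{thm:GS}
Let $\nu\ge2$ and $\beta=\infty$. Then \eqref{LROeq} holds, and $m_s$ and $\omega_\pm$ are continuous functions of $(\kappa,g)\in\R\times(0,\infty)$.
\end{theorem}

In both settings, $m_s>0$ for large $g/|\kappa|$ and low temperature \cite{GK}. We obtain the continuity of the transition.

\begin{corollary}
\label{cor}
In the parameter ranges of Theorems~\ref{thm:T} and \ref{thm:GS}, at every boundary point of the set $\{m_s>0\}$ we have $m_s=0$, and the periodic equilibrium state is unique. In particular, let $\nu\ge2$, $\beta=\infty$, $\kappa\ne0$, and $g_c:=\inf\{g>0: m_s>0\}$. Then $g_c<\infty$, and $m_s\to0$ as $g\searrow g_c$.
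\end{corollary}

\begin{remark}
We compare these statements with earlier work and indicate their limits.
\begin{enumerate}
\item The inequality $m_{\rm LRO}\le m_s$ is a general fact \cite{Gr,KT}. The new part of \eqref{LROeq} is the reverse inequality, which fails at an ordinary first-order transition.
\item The Lee--Yang theorem \cite{LY} was extended to quantum spins by Asano \cite{As} and by Suzuki and Fisher \cite{SF}. Rayudu, Misawa, Zhao and Takahashi \cite{RMZT} recently proved a Lee--Yang theorem for interacting fermions. Lemma~\ref{lem:free} below is a statement of that kind, and we do not claim it as new. The usual consequences of such theorems, such as analyticity, clustering and spectral gaps \cite{FR,RT}, need a non-zero field. Our results concern zero field.
\item Reflection positivity enters only in Sec.~\ref{sec:cont}, through the infrared bound of \cite{GK}. Theorem~\ref{thm:class} holds with the same proof for any $2$-periodic choice of the signs $(-1)^{\theta_\mu(x)}$, including the model without flux. For $\kappa=0$ it gives the classification for the nearest-neighbor Ising model.
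\item We do not prove that $m_s$ is monotone in $g$, or that the correlation length diverges at $g_c$. Nor do we prove the expected inequality $g_c>0$ at zero temperature; compare \cite{GM,WCT,LJY}. No statement above depends on these properties. For $\nu=2$ and $\beta<\infty$ we obtain Theorem~\ref{thm:class} but not the continuity of $m_s$.
\end{enumerate}
\end{remark}

\section{Lee--Yang Weights and Effective Couplings}
\label{sec:LY}

This section is independent of the model. Let $V$ be a finite set. A \emph{weight} is a function $P:\{\pm1\}^V\to\mathbb C$. We write
\[
\lambda_P(F)=\sum_sP(s)F(s),\qquad \Pi_p=\frac{1+s_p}2,\qquad \Pi_S=\prod_{p\in S}\Pi_p,
\]
and we denote the all-plus configuration by $+$. We call $P$ a \emph{Lee--Yang (LY) weight} if the multiaffine polynomial
\[
\hat P(z)=\sum_sP(s)\prod_{p:\,s_p=-1}z_p
\]
has no zero in the open unit polydisc. By Hurwitz's theorem, this is equivalent to $P(+)\neq0$ together with
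\[
\lambda_P(e^{h\cdot s})\ne0\quad\text{for all }h\in\mathbb H^V,\qquad \mathbb H:=\{\re h>0\}.
\]
By the same theorem, the set $\cL$ consisting of the LY weights and $0$ is closed. We use three standard properties.

\begin{itemize}
\item[(L1)] A product of LY weights is LY. This is the Asano contraction \cite{As,Ru71}. The weights $1+as_ps_q$ with $0\le a\le1$, and $e^{h\cdot s}$ with all $\re h_p\ge0$, are LY. A marginal of a weight in $\cL$ on a subset of $V$ is in $\cL$.
\item[(L2)] If $P\in\cL$, then $|P(s)|\le|P(+)|$ for all $s$. To see this, set $z_p=z$ where $s_p=-1$ and $z_p=0$ elsewhere, and compare the leading and constant coefficients. Applied to the marginal on one point, this gives
\[
\re\big[\lambda_P(1)\overline{\lambda_P(s_p)}\big]=|\lambda_P(\Pi_p)|^2-|\lambda_P(1-\Pi_p)|^2\ge0 .
\]
\item[(L3)] Let $P^\dagger(s)=\overline{P(-s)}$. If $P\in\cL$, then $P+P^\dagger\in\cL$; see Ruelle \cite{Ru10}. Indeed, the polynomials of $P$ and $P^\dagger$ have equal moduli on the unit torus. If $\hat P$ has no zero in the closed polydisc, the maximum principle shows that $P+\zeta P^\dagger$ is LY for $|\zeta|<1$. The general case follows by taking limits.
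\end{itemize}

Let $P$ be LY and $h\in\mathbb H^V$. Define
\[
\langle F\rangle_h=\frac{\lambda_P(Fe^{h\cdot s})}{\lambda_P(e^{h\cdot s})},\qquad \mu_p(h)=\re\langle s_p\rangle_h .
\]
Since $\re h_p$ can be lowered slightly, (L2) gives $\mu_p(h)>0$. We set
\begin{equation}
d(p,q)=\sup_{h\in\mathbb H^V}\Big|\log\frac{\mu_p(h)}{\mu_q(h)}\Big|,\qquad \tau(p,q)=e^{-d(p,q)}.
\end{equation}
The function $d$ obeys the triangle inequality. We call $\tau$ the \emph{effective coupling}, because it measures how much ferromagnetic coupling can be removed from $P$.

\begin{lemma}
\label{lem:metric}
Let $P$ be LY, $p\ne q$ and $0\le a<1$. Then $(1-as_ps_q)P$ is LY if and only if $a\le\tau(p,q)$.
\end{lemma}

\begin{proof}
Let $0<a<\tau(p,q)$, and suppose that the new weight is not LY. Then $\langle s_ps_q\rangle_h=1/a$ for some $h\in\mathbb H^V$. Let $h'$ be obtained by adding $i\pi/2$ to $h_p$. This multiplies $e^{h\cdot s}$ by $is_p$, so that
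\[
\langle s_p\rangle_{h'}=\frac1{\langle s_p\rangle_h},\qquad \langle s_q\rangle_{h'}=\frac{\langle s_ps_q\rangle_h}{\langle s_p\rangle_h}=\frac1a\langle s_p\rangle_{h'} .
\]
Hence $\tau(p,q)\le a$, a contradiction. The case $a=\tau(p,q)$ follows because $\cL$ is closed.

Conversely, let $P'=(1-as_ps_q)P$ be LY, and mark its expectations by a prime. We have $(1-a^2)P=(1+as_ps_q)P'$ and $(s_p-as_q)(1+as_ps_q)=(1-a^2)s_p$. Therefore
\[
\langle s_p-as_q\rangle_h=\frac{(1-a^2)\langle s_p\rangle'_h}{1+a\langle s_ps_q\rangle'_h}
=\frac{1-a^2}{\langle s_p\rangle'_{h'}+a\langle s_q\rangle'_{h'}} .
\]
The real part is positive, so $\mu_p\ge a\mu_q$. The same holds with $p$ and $q$ exchanged.
\end{proof}

By Lemma~\ref{lem:metric}, (L1) and (L3), the distance $d$ does not increase when $P$ is multiplied by an LY weight, or when $P$ is replaced by a non-zero $P+P^\dagger$.

\begin{lemma}
\label{lem:pin}
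Let $P$ be LY, $\lambda=\lambda_P$, $S_0\subset S\subset V$ and $D>0$.
\begin{enumerate}
\item Let $\xi\in\{\pm1\}^S$. If $\xi_p\ne\xi_{p'}$ for two points with $d(p,p')\le D$, then $|\lambda(1_{s|_S=\xi})|\le\tanh(D/2)\,|\lambda(\Pi_S)|$.
\item If each point of $S$ is within distance $D$ of $S_0$, then
\[
|\lambda(\Pi_S)|\le e^{D|S\setminus S_0|}|\lambda(\Pi_{S_0})| .
\]
Consequently $|\lambda(F)|\le2^{|S|}e^{D|S\setminus S_0|}\|F\|_\infty|\lambda(\Pi_{S_0})|$ for every function $F$ of $s|_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply (L2) to the marginal on $S$ of $(1-e^{-D}s_ps_{p'})P$. For (2), add the points of $S\setminus S_0$ one at a time. When $p'$ is added to a set $S'\supset S_0$, part (1) gives
\[
|\lambda(\Pi_{S'})|\ge\big(1-\tanh(D/2)\big)|\lambda(\Pi_{S'}\Pi_{p'})|\ge e^{-D}|\lambda(\Pi_{S'}\Pi_{p'})| .
\]
The last assertion follows from (L2).
\end{proof}

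The next lemma says that weak couplings in parallel add up.

\begin{lemma}
\label{lem:parallel}
Let $P$ be LY and $p\ne q$. For $i=1,\dots,n$, let $p_i,q_i\in V$ and $a_i\ge0$ satisfy
\[
d(p,p_i)\le\tfrac1{10},\qquad d(q,q_i)\le\tfrac1{10},\qquad a:=\textstyle\sum_ia_i\le10^{-3}.
\]
Put $F=\prod_i(1-a_is_{p_i}s_{q_i})$. If $FP$ is LY, then $\tau(p,q)\ge a/4$.
\end{lemma}

\begin{proof}
Call a weight $Q$ self-dual if $Q^\dagger=Q$. Then $\lambda_Q$ is real on real even functions and imaginary on real odd ones. Hence the matrix
\[
\mathsf M(Q)=\begin{pmatrix}\lambda_Q(1)&i\lambda_Q(s_q)\\ i\lambda_Q(s_p)&-\lambda_Q(s_ps_q)\end{pmatrix}
\]
is real. Multiplying $Q$ by $e^{i\alpha s_p+i\alpha's_q}$ with real $\alpha,\alpha'$ preserves self-duality. It multiplies $\mathsf M(Q)$ by arbitrary rotations from the left and the right, so it can make $\mathsf M(Q)$ diagonal. We note that
\begin{equation}
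\label{det}
\det\mathsf M(Q)\le0\qquad\text{for self-dual }Q\in\cL .
\end{equation}
Otherwise the diagonal form has $\lambda_Q(1)\lambda_Q(s_ps_q)<0$. Then the expression $\lambda_Q(1)+\lambda_Q(s_ps_q)\tanh h_p\tanh h_q$ vanishes for some $h_p,h_q\in\mathbb H$, which contradicts (L1).

Fix $h\in\mathbb H^V$. By symmetry we may assume $\mu_q\le\mu_p$ at this $h$, and we have to show that $\mu_q/\mu_p\ge a/4$. Let
\[
P_1=\frac{i\,e^{h\cdot s}P}{2\lambda_P(e^{h\cdot s})},\qquad Q_0=P_1+P_1^\dagger .
\]
Then $\lambda_{Q_0}(1)=0$, $\lambda_{Q_0}(s_p)=i\mu_p$ and $\lambda_{Q_0}(s_q)=i\mu_q$. So $\mathsf M(Q_0)$ has determinant $-\mu_p\mu_q$ and norm at least $\mu_p$. We diagonalize it as above and multiply by a real constant. This gives a self-dual LY weight $Q$ for which $\lambda=\lambda_Q$ satisfies
\[
\lambda(1)=\tau_0,\qquad\lambda(s_p)=\lambda(s_q)=0,\qquad\lambda(s_ps_q)=1,\qquad 0<\tau_0\le\mu_q/\mu_p\le1 .
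\]
The distances for $Q$ are at most those for $P$. Since $F$ is real and even, $FQ$ is self-dual, and it belongs to $\cL$ by (L1) and (L3).

We have $\lambda(\Pi_p\Pi_q)\le1/2$, and we apply Lemma~\ref{lem:pin} with $S_0=\{p,q\}$ and $D=1/10$. The function $s_ps_q-s_{p_i}s_{q_i}$ is non-zero on at most $8$ configurations of its spins, and part (1) applies to each of them. Thus
\[
|1-\lambda(s_{p_i}s_{q_i})|\le8\cdot2\cdot\tanh(1/20)\cdot e^{1/5}/2<1/2 .
\]
By part (2), a product of $k$ factors $s_{p_i}s_{q_i}$ and one of $1,s_p,s_q,s_ps_q$ has $|\lambda(\cdot)|\le2\cdot5^k$. Expanding $F$, we find
\begin{gather*}
\lambda(F)\le\tau_0-\frac a2+2(e^{5a}-1-5a)\le\tau_0-\frac a2+26a^2,\\
|\lambda(Fs_p)|,\ |\lambda(Fs_q)|,\ |\lambda(Fs_ps_q)-1|\le2(e^{5a}-1)\le11a .
\end{gather*}
Now \eqref{det} for $FQ$ gives $\lambda(F)\lambda(Fs_ps_q)\ge-121a^2$, so $\lambda(F)\ge-124a^2$. Hence $\tau_0\ge a/2-150a^2\ge a/4$.
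\end{proof}

\section{Harnack Inequality and Stability of the Lee--Yang Property}
\label{sec:Harnack}

The goal of this section is Proposition~\ref{prop:defects}, a zero-free theorem for the fermion system with perturbations of either sign.

\subsection{Circuits}

Let $\cV$ be the vector space with orthonormal basis $\psi(x),\psi^\dagger(x)$, $x\in\Lambda$. A \emph{Gaussian operator} $G$ is a product of exponentials of traceless quadratic operators. It acts on $\cV$ by $\Ad_Gv=GvG^{-1}$, and
\begin{equation}
\label{trace}
(\tr G)^2=\det(1+\Ad_G).
\end{equation}
This is the character formula for the spin representation; see, e.g., \cite{Kl}.

Let $\cJ v=\frac12[\sum_xs_x,v]$. This is a self-adjoint involution of $\cV$. We call $G$, or a non-zero multiple of $G$, \emph{passive} if
\[
\langle\Ad_Gv,\cJ\Ad_Gv\rangle\ge\langle v,\cJ v\rangle\qquad\text{for all }v\in\cV .
\]
Products of passive operators are passive. There are two basic examples.

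First, $e^{hs_x}$ acts as $e^{2h\cJ}$ on the span of $\psi(x),\psi^\dagger(x)$. It is passive for $\re h\ge0$, and the inequality is strict on that span if $\re h>0$.

Second, for an edge $\{x,y\}$ and $|\zeta|=1$, let
\[
k_{xy}=\zeta\psi^\dagger(x)\psi(y)+\bar\zeta\psi^\dagger(y)\psi(x).
\]
The map $[k_{xy},\cdot]$ on $\cV$ is self-adjoint. It anticommutes with $\cJ$, because $x$ and $y$ lie on different sublattices. So $e^{uk_{xy}}$ preserves the form $\langle v,\cJ v\rangle$ for all real $u$.

A \emph{circuit} consists of even operators $G_i$, called layers, and couplings $j_{e,i}\ge0$. Here $i$ runs over a cyclic group $\Z_{\mathcal N}$, and $e$ over the edges of $\Lambda$. Its weight on $V=\Lambda\times\Z_{\mathcal N}$ is
\[
P(s)=\prod_i\langle s_{\cdot,i-1}|G_i|s_{\cdot,i}\rangle\,\exp\Big[\sum_{e=\{x,y\}}j_{e,i}\,s_{x,i}s_{y,i}\Big],
\]
where $|s\rangle$ is the joint eigenbasis of the $s_x$. Thus $\lambda_P(e^{h\cdot s})$ is the trace of the ordered product of the operators $G_i\exp[\sum j_{e,i}s_xs_y+\sum h_{x,i}s_x]$.

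\begin{lemma}
\label{lem:free}
A circuit with passive layers has an LY weight.
\end{lemma}

\begin{proof}
By (L1) we may take all couplings to be zero. For $h\in\mathbb H^V$, the operator $G=\prod_iG_i\exp[\sum_xh_{x,i}s_x]$ increases the form strictly. Hence $\Ad_G$ has no eigenvalue of modulus one, and $\tr G\ne0$ by \eqref{trace}.

It remains to check that $\langle+|G_i|+\rangle\neq0$. Apply \eqref{trace} to $G_i\exp[h\sum_xs_x]$ and let $h\to\infty$. This shows that $\langle+|G_i|+\rangle^2$ is the determinant of the compression of $\Ad_{G_i}$ to the subspace $\cJ=1$. That compression is injective by passivity.
\end{proof}

We now discretize the imaginary time. Put $T=\beta$ and $n=1$ if $\beta<\infty$. Put $T=1$ and let $n$ be a large integer if $\beta=\infty$. Let $\delta=T/N$ with an integer $N$.

Write $H_K=K_1+\dots+K_{2\nu}$, where each $K_\alpha$ is a sum of terms $|\kappa|k_{xy}$ over a perfect matching of $\Lambda$. Let
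\[
j=\frac{\delta J}{4\nu+1},\qquad\theta=\frac{\delta|\kappa|}2,\qquad E=\exp\Big[j\sum_{\{x,y\}}s_xs_y\Big],
\]
and
\begin{equation}
\label{Trotter}
\cT=Ee^{-\delta K_1/2}E\cdots Ee^{-\delta K_{2\nu}/2}Ee^{-\delta K_{2\nu}/2}E\cdots Ee^{-\delta K_1/2}E .
\end{equation}
The \emph{Trotter circuit} is the circuit for $\tr\cT^{Nn}$. Each factor $\cT$ contributes an identity layer followed by $4\nu$ layers made of gates $e^{-\theta k_{xy}}$. All couplings equal $j$.

Fix an even $w$ and a multiple $\ell$ of $w$. Let
\[
B=\{1,\dots,\ell\}^\nu,\qquad B_r=\{1-r,\dots,\ell+r\}^\nu,\qquad R=\lceil\log N\rceil .
\]
Let $b$ be the least multiple of $w$ with $b\ge\ell+2R$, and let $L$ be a multiple of $b$. For an even operator $W$ supported in $B$, let $\cW$ be the sum of its $N_{\rm c}=|\Lambda|/b^\nu$ translates by $b\Z^\nu$. We shall study
\begin{equation}
\label{ZW}
Z(W)=\tr\big(e^{\varepsilon\cW}\cT^N\big)^n .
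\end{equation}
Its circuit arises from the Trotter circuit by inserting $nN_{\rm c}$ \emph{defects}. Each defect is a translate of $e^{\varepsilon W}$, placed in an identity layer. The \emph{zone} of a defect at $B$ in the layer $i_0$ is
\[
\cZ=B_R\times\{i_0,\dots,i_0+N\},
\]
and the other zones are its translates. Different zones are disjoint.

A \emph{modification of a circuit in a set} $U\subset V$ is a finite sequence of operations of two types:
\begin{itemize}
\item lowering a coupling $j_{e,i}$ with $e\times\{i\}\subset U$ to a non-negative value;
\item multiplying a layer $G_i$ from the right by a passive operator that involves only sites $x$ with $(x,i)\in U$.
\end{itemize}

In the next subsection we fix a zone $\cZ$ and a circuit with the following property.
\begin{itemize}
\item[(H)] The circuit arises from the Trotter circuit by inserting some defects of other zones and by a modification in $V\setminus\cZ$. It has an LY weight, and so does every modification of it in $\cZ$.
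\end{itemize}

\subsection{A uniform bound on the effective coupling}

The coupling $j$ on a single time slice is of order $1/N$. Nevertheless, the effective coupling does not tend to zero.

\begin{proposition}[Harnack inequality]
\label{prop:Harnack}
There are $c\in(0,1)$ and $N_0$, depending only on $\nu,\kappa,g,T$, such that \textup{(H)} and $N\ge N_0$ imply
\[
\tau\big((x,i_0),(y,i_0)\big)\ge c\qquad\text{for every edge }\{x,y\}\subset B .
\]
\end{proposition}

\begin{proof}
Let $n_r=\lfloor2^{-r-1}N\rfloor$ and $I_r=\{i_0,\dots,i_0+n_0+\dots+n_{r-1}\}$, with $I_0=\{i_0\}$. For $0\le r\le R$, let $\tau_r$ be the minimum of $\tau((x,i),(y,i))$ over the edges $\{x,y\}\subset B_r$ and $i\in I_r$. Any one of the corresponding couplings may be lowered to zero. So Lemma~\ref{lem:metric} gives
\begin{equation}
\label{apriori}
\tau_r\ge\tanh j .
\end{equation}
We take $N$ so large that $\tanh j\ge j/2$ and $\theta/\sqrt{\tanh j}\le1/2$.

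\emph{Step 1: regularity in time.} We claim that
\begin{equation}
\label{time}
d\big((x,i-1),(x,i)\big)\le\frac{4\theta}{\sqrt{\tau_{r+1}}}\qquad\text{for }r<R,\ x\in B_r,\ i\in I_{r+1}\setminus\{i_0\}.
\end{equation}
If the layer $G_i$ acts trivially on $x$, the distance is zero. Otherwise $G_i$ is the product of a gate $e^{-\theta k}$, where $k=k_{xy}$ and $y\in B_{r+1}$, and an even operator supported away from $x$ and $y$.

For real $u$, put $s_x(u)=e^{uk}s_xe^{-uk}$. The operator $k$ commutes with $s_x-s_y$ and anticommutes with $s_x+s_y$. Also $k^2=(1+s_xs_y)/2$. Therefore
\[
s_x(u)=s_x\cosh^2u+s_y\sinh^2u+2Y\sinh u\cosh u,\qquad Y=-\tfrac12(s_x+s_y)k .
\]
The same formula holds with $x$ and $y$ exchanged.

Fix $h\in\mathbb H^V$. Let $\langle X\rangle$ be the factor by which $\lambda_P(e^{h\cdot s})$ changes when $G_i$ is replaced by $G_iX$. For $\zeta\in\mathbb H$ the operator $e^{\zeta s_x(u)}$ is passive, so (H) gives $1+\langle s_x(u)\rangle\tanh\zeta\ne0$. The range of $\tanh$ on $\mathbb H$ contains $\mathbb H\setminus\{1\}$. Hence $\langle s_x(u)\rangle$ has a non-negative real part or equals $-1$. The second case is excluded by continuity in $u$, starting from $u=0$. The same argument applies to $s_y(u)$.

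Write $\mu_x=\mu_{(x,i)}(h)$ and $\mu_y=\mu_{(y,i)}(h)$. We have shown that the quadratic form
\[
\mu_x\xi^2+\mu_y\eta^2+2\xi\eta\re\langle Y\rangle
\]
is non-negative for $|\eta|<|\xi|$ and for $|\xi|<|\eta|$. Thus $|\re\langle Y\rangle|\le\sqrt{\mu_x\mu_y}$. Since $s_xG_i=G_is_x(\theta)$, we have $\mu_{(x,i-1)}=\re\langle s_x(\theta)\rangle$, and so
\[
\big|\sqrt{\mu_{(x,i-1)}}-\sqrt{\mu_x}\cosh\theta\big|\le\sqrt{\mu_y}\sinh\theta .
\]
Put $v=\tau_{r+1}^{-1/2}\ge1$. Then $\sqrt{\mu_y}\le v\sqrt{\mu_x}$ and $v\theta\le1/2$. Hence $\sqrt{\mu_{(x,i-1)}/\mu_x}$ lies between $1-v\theta\ge e^{-2v\theta}$ and $e^{v\theta}$. This proves \eqref{time}.

\emph{Step 2: bootstrap.} Let $r<R$, let $\{x,y\}\subset B_r$ be an edge, and let $i\in I_r$. Put
\[
n'=1+\min\Big\{n_r,\ \Big\lfloor\frac{\sqrt{\tau_{r+1}}}{40\theta}\Big\rfloor\Big\},
\]
where the second entry is omitted if $\theta=0$. The slices $i'=i,\dots,i+n'-1$ lie in $I_{r+1}$. By \eqref{time}, $(x,i')$ is within distance $1/10$ of $(x,i)$, and similarly for $y$.

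By (H), we may multiply $P$ by $\prod_{i'}(1-a's_{x,i'}s_{y,i'})$ for any $0\le a'\le\tanh j$, since this only lowers couplings in $\cZ$. Lemma~\ref{lem:parallel} yields
\[
\tau\big((x,i),(y,i)\big)\ge\tfrac14\min\{n'\tanh j,\,10^{-3}\}.
\]
The numbers $Nj$ and $\theta/j$ do not depend on $N$. Hence there is $c_1\in(0,1)$, depending only on $\nu,\kappa,g,T$, such that
\[
\tau_r\ge c_1\min\{2^{-r},\sqrt{\tau_{r+1}}\}.
\]
The numbers $\tilde\tau_r=\tau_r/c_1^2$ then satisfy $\tilde\tau_r\ge\min\{2^{-r},\sqrt{\tilde\tau_{r+1}}\}$. We iterate this and use \eqref{apriori} and $r2^{-r}\le1$ to get
\[
\tilde\tau_0\ge\min\big\{\tfrac12,\ (\tanh j)^{2^{-R}}\big\}.
\]
Since $2^R\ge N^{\log2}$, the second entry tends to $1$ as $N\to\infty$. So we may take $c=c_1^2/2$.
\end{proof}

Fix $h\in\mathbb H^V$. For an even operator $X$ supported in $B$, let $\phi(X)$ be the value of $\lambda_P(e^{h\cdot s})$ after $G_{i_0}$ is replaced by $G_{i_0}X$. On functions of the $s_x$, the functional $\phi$ is given by a weight on $B$, which we call its diagonal weight.

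\begin{lemma}
\label{lem:local}
Assume \textup{(H)} and $N\ge N_0$.
\begin{enumerate}
\item The diagonal weight of $\phi$ is in $\cL$. It remains in $\cL$ after multiplication by $1\pm as_xs_y$, for $x,y\in B$ and $0\le a\le c^{\nu\ell}$.
\item Let $B'\subset B$ be a cube of side $\ell'$, and $x\in B'$. For every even $X$ supported in $B'$,
\[
|\phi(X)|\le C(\ell')\,\|X\|\,|\phi(\Pi_x)| ,
\]
where $C(\ell')$ depends only on $\ell'$, $\nu$ and $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Proposition~\ref{prop:Harnack}, the triangle inequality, Lemma~\ref{lem:metric} and (L1).

For (2), let $\gamma_\alpha$ be the Majorana operators of $B'$, and let $S'=\sum_{y\in B'}s_y$. Consider
\[
X(\zeta)=e^{S'/2}\prod_{\alpha<\alpha'}(1+\zeta_{\alpha\alpha'}\gamma_\alpha\gamma_{\alpha'})\,e^{S'/2},
\]
with a fixed order of the factors. For small $\zeta$ this is a non-zero multiple of a Gaussian operator. At $\zeta=0$ it increases the form strictly on the part of $\cV$ belonging to $B'$. So it is passive on a polydisc whose radius $\varrho$ depends only on $\ell'$ and $\nu$.

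By (H), the multiaffine polynomial $\phi(X(\zeta))$ has no zero in this polydisc. By (L2), its coefficients of degree $k$ are bounded by $\varrho^{-k}|\phi(e^{S'})|$. The operator coefficients of $X(\zeta)$ span all even operators on $B'$. Thus $|\phi(X)|\le C\|X\|\,|\phi(e^{S'})|$. Finally, Lemma~\ref{lem:pin}(2) with $D=\nu\ell'\log(1/c)$ bounds $|\phi(e^{S'})|$ by a constant times $|\phi(\Pi_x)|$.
\end{proof}

\subsection{Insertion of the defects}

Let $\sigma=\ell^{-\nu}\sum_{x\in B}s_x$. Let $A\ne0$ be a self-adjoint even operator supported in $\{1,\dots,w\}^\nu$. Let $\bar A$ be the average of its $(\ell/w)^\nu$ translates by $w\Z^\nu$ that lie in $B$. We use two families of observables:
\begin{align*}
\text{(I)}\quad&W(t)=t\sigma-\sigma^2,&&t\in\Omega:=\mathbb H;\\
\text{(II)}\quad&W(t)=\sigma+t\bar A,&&t\in\Omega:=\{t\in\mathbb C:|t|\,C(w)\|A\|<1\}.
\end{align*}
In both cases $\Omega$ does not depend on $\ell$. Let $\Omega'$ be an open convex set that meets the real axis and has compact closure in $\Omega$.

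\begin{proposition}
\label{prop:defects}
For each $\ell$ there is $\varepsilon_0>0$ such that $Z(W(t))\ne0$ for all $t\in\Omega'$, $0<\varepsilon<\varepsilon_0$, $N\ge N_0$, $n$ and $L$.
\end{proposition}

\begin{proof}
\emph{Step 1: one defect.} We show that there is $\varepsilon_0>0$ such that
\begin{equation}
\label{onedefect}
\phi(e^{\varepsilon W(t)})\ne0\qquad(0<\varepsilon<\varepsilon_0,\ t\in\Omega')
\end{equation}
for every non-zero linear functional $\phi$ with the two properties in Lemma~\ref{lem:local}. These properties are closed conditions in a finite-dimensional space. If the claim fails, there are such functionals $\phi_k\to\phi$ of norm one, together with $\varepsilon_k\searrow0$ and $t_k\to t\in\Omega$, for which
\begin{equation}
\label{expand}
0=\phi_k(e^{\varepsilon_kW(t_k)})=\phi_k(1)+\varepsilon_k\phi_k(W(t_k))+O(\varepsilon_k^2).
\end{equation}
Thus $\phi(1)=0$. Property (2) with $B'=B$ then gives $\phi(s_x)=2\phi(\Pi_x)\ne0$ for all $x\in B$.

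The linear form $\sum_xh_x\phi(s_x)$ is the limit of $\eta^{-1}\phi(e^{\eta h\cdot s})$ as $\eta\searrow0$. By Hurwitz's theorem it has no zero in $\mathbb H^B$. This forces all $\phi(s_x)$ to have the same argument. After multiplying all the functionals by one phase, we may assume $\phi(s_x)>0$. By (L2), $\re[\phi_k(1)\overline{\phi_k(s_x)}]\ge0$. We divide by $\varepsilon_k$ and use \eqref{expand} to obtain
\begin{equation}
\label{sign}
\re\phi(W(t))\le0 .
\end{equation}

In case (I), apply (L2) to the diagonal weight multiplied by $1\pm as_xs_y$, with a small $a>0$. This gives
\[
\pm a\,\re\phi(s_xs_y)\,\big[\phi(s_x)\pm a\phi(s_y)\big]\ge0
\]
for both signs. Hence $\re\phi(s_xs_y)=0$, and $\re\phi(W(t))=\phi(\sigma)\re t>0$.

In case (II), apply property (2) to each translate of $A$, and average over the sites $x$ of its cube. This gives $|\phi(\bar A)|\le C(w)\|A\|\phi(\sigma)/2$, so again $\re\phi(W(t))>0$.

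Both cases contradict \eqref{sign}, which proves \eqref{onedefect}. We decrease $\varepsilon_0$ so that also $\langle+|e^{\varepsilon W(t)}|+\rangle\ne0$.

\emph{Step 2: all defects.} Number the defects. We prove the following statement by induction on $k$: if the first $k$ defects are inserted in the Trotter circuit, then every modification outside their zones has an LY weight.

For $k=0$ this is Lemma~\ref{lem:free}. Assume it for $k$. Take a circuit with the first $k$ defects, modified outside the first $k+1$ zones. The zones are disjoint, so this circuit satisfies (H) for the zone of the next defect. By Lemma~\ref{lem:local} and \eqref{onedefect}, inserting that defect leaves $\lambda_P(e^{h\cdot s})$ non-zero for all $h\in\mathbb H^V$. The value $P(+)$ also stays non-zero. This completes the induction.

Finally, let $h\to0$. By Hurwitz's theorem, $Z(W(t))$ either has no zero in $\Omega'$ or vanishes identically. It is positive for real $t$, because $\cT$ and $e^{\varepsilon\cW}$ are then positive definite.
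\end{proof}

\section{Classification of the equilibrium states}
\label{sec:class}

We now prove Theorem~\ref{thm:class}. Write $M=2m_s\le1$. Let $\cE_w$ be the set of equilibrium states of period $w$, and let $f[H']$ be the free energy per site of a periodic Hamiltonian $H'$. We use the following standard facts of the variational theory; see \cite{AM} and \cite[Sec.~6.2]{BR}.

\begin{itemize}
\item[(E1)] If $\omega\in\cE_w$ and $H_1$ is a periodic even interaction of finite range, then $f[H]-f[H-H_1]$ is at least the expectation of $H_1$ per site in $\omega$.
\item[(E2)] Periodic states vanish on odd operators. The set $\cE_w$ is non-empty, convex and weak$^*$ compact. Its extreme points are ergodic, so they satisfy $\omega(\sigma^2)\to r(\omega)^2$ as $\ell\to\infty$.
\item[(E3)] If the parameters $(\kappa,g,\beta^{-1})$ converge, every limit of corresponding states in $\cE_w$ is an equilibrium state at the limiting parameters. The one-sided derivatives of the free energy along an interaction of period $w$ are the extreme values of its expectation per site on $\cE_w$.
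\end{itemize}

In particular, $|r(\omega)|\le M$ on $\cE_w$, and $r(\omega)=M$ for some extreme point $\omega$.

We compare \eqref{ZW} with a time-independent perturbation. Let $Z_0=\tr e^{-nTH}$, and define
\[
\Phi(t)=\frac1{\varepsilon nN_{\rm c}}\log\frac{|Z(W(t))|}{Z_0},\qquad
F_\Lambda(W)=\frac1{\varepsilon nN_{\rm c}}\log\frac{\tr e^{-nTH+n\varepsilon\cW}}{Z_0},
\]
the latter for self-adjoint $W$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}
\label{lem:compare}
There is $C_\ell$, independent of $\varepsilon,N,n,L$, such that the following holds for $\varepsilon,\delta\le1$ with $\eta=C_\ell(\varepsilon+\delta b^\nu/\varepsilon)$:
\begin{align*}
\Phi(t)&\le\|W(t)\|+T\|[H,W(t)]\|+\eta&&(t\in\Omega'),\\
|\Phi(t)-F_\Lambda(W(t))|&\le\eta&&(t\in\Omega'\cap\R).
\end{align*}
\end{lemma}

Let $L\to\infty$, and also $n\to\infty$ if $\beta=\infty$. Then $F_\Lambda(W)$ converges to
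\[
F(W)=\frac{Tb^\nu}{\varepsilon}\Big(f[H]-f\Big[H-\frac\varepsilon T\cW\Big]\Big).
\]
The functional $F$ is convex and monotone in $W$, and $F(W+a)=F(W)+a$ for real $a$. By (E1),
\begin{equation}
\label{lower}
F(W)\ge\omega(W)\qquad(\omega\in\cE_w).
\end{equation}

\begin{lemma}
\label{lem:upper}
There are numbers $\eta_\ell\to0$, independent of $\varepsilon$ and $b$, such that $F(a\sigma)\le a(M+\eta_\ell)$ for $0\le a\le3$ and $\varepsilon\le T/3$.
\end{lemma}

\begin{proof}
Let $h=\ell^{-1/2}$, and let $S$ be the sum of $s_x$ over all the cubes $B+b\Z^\nu$. Since $\varepsilon a/T\le1\le h\ell^\nu$, convexity gives
\[
F(a\sigma)\le\frac{ab^\nu}{h\ell^\nu}\big(f[H]-f[H-hS]\big).
\]
Remove the hopping and the interaction on all edges that leave one of the cubes. This changes $b^\nu$ times each free energy by at most $C\ell^{\nu-1}$, and the contribution of the exterior then cancels. The free energy of an isolated cube with the term $-h\sum s_x$ differs from $\ell^\nu f(2h)$ by at most $C\ell^{\nu-1}$, and likewise for $h=0$. Hence
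\[
F(a\sigma)\le a\Big[\frac{f(0)-f(2h)}h+\frac{4C}{h\ell}\Big].
\]
The bracket tends to $M$ as $\ell\to\infty$.
\end{proof}

For each multiple $\ell$ of $w$, we choose the remaining parameters in the following order.
\begin{enumerate}
\item Choose $\varepsilon<\min\{\varepsilon_0,T/3,1\}$ with $C_\ell\varepsilon\le1/\ell$.
\item Choose $N\ge\max\{N_0,T\}$ with $C_\ell\delta b^\nu/\varepsilon\le1/\ell$. This is possible because $\delta=T/N$ and $b=O(\log N)$.
\item Choose $L$, and $n$ if $\beta=\infty$, so that $|F_\Lambda(W(t))-F(W(t))|\le1/\ell$ on $\Omega'\cap\R$. The convergence is uniform there, because these functions of $t$ have a common Lipschitz constant.
\end{enumerate}
Call the resulting functions $\Phi_\ell$ and $F_\ell$.

By Proposition~\ref{prop:defects}, each $\Phi_\ell$ is harmonic on $\Omega'$. The norms $\|W(t)\|$ and $\|[H,W(t)]\|$ are bounded uniformly in $\ell$, since $\sigma$ and $\bar A$ are averages of local operators. By Lemma~\ref{lem:compare} and \eqref{lower}, the $\Phi_\ell$ are uniformly bounded above on $\Omega'$ and uniformly bounded below at its real points. So a subsequence converges locally uniformly to a harmonic function $\Phi_\infty$. Along this subsequence,
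\begin{equation}
\label{analytic}
\Phi_\infty(t)=\lim_\ell F_\ell(W(t))\quad\text{is real analytic on the interval }\Omega'\cap\R .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
\emph{Step 1: every pure phase has $|r|=M$.} Use the family (I). Let $0<t_0<1$, and let $\Omega'$ be the rectangle $t_0<\re t<3$, $|\operatorname{Im}t|<1$. By \eqref{lower} and (E2), every extreme point of $\cE_w$ with $r(\omega)=r$ satisfies
\begin{equation}
\label{parabola}
\Phi_\infty(t)\ge tr-r^2\qquad(t_0<t<3).
\end{equation}
On the other hand, $t\sigma-\sigma^2\le(t-2M)\sigma+M^2$. For $2<t<3$, Lemma~\ref{lem:upper} therefore gives
\[
\Phi_\infty(t)\le(t-2M)M+M^2=tM-M^2 .
\]
Taking $r=M$ in \eqref{parabola}, we see that equality holds on $(2,3)$. By \eqref{analytic}, it holds on all of $(t_0,3)$. Thus $tr-r^2\le tM-M^2$ for $t_0<t<3$. Since $t_0$ is arbitrary, we may let $t\to0$, and we obtain $r^2\ge M^2$. Hence $r=\pm M$.

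\emph{Step 2: the state with $r=M$ is unique.} Let $\omega$ and $\omega'$ be periodic equilibrium states with $r=M$. Let $A\neq0$ be a local self-adjoint even operator. After translating $A$ by a common period and enlarging that period, we may assume that $\omega,\omega'\in\cE_w$ and that $A$ is supported in $\{1,\dots,w\}^\nu$.

Use the family (II), with $\Omega'$ a disc around $0$. Lemma~\ref{lem:upper} and \eqref{lower} give
\[
\Phi_\infty(0)\le M,\qquad\Phi_\infty(t)\ge M+t\,\omega(A)\quad\text{for small real }t .
\]
Since $\Phi_\infty$ is differentiable at $0$, we get $\omega(A)=\Phi_\infty'(0)$. The same holds for $\omega'$, so $\omega=\omega'$. Such a state exists in $\cE_2$, which proves (1).

\emph{Step 3: conclusion.} By the particle-hole symmetry, $\omega_-$ is the only periodic equilibrium state with $r=-M$. By Step 1, the extreme points of each $\cE_w$ are among $\omega_\pm$. The Krein--Milman theorem gives (2).

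The hopping and interaction terms are particle-hole invariant, so they have the same expectations in all periodic equilibrium states. By (E3), the concave function $(\beta\kappa,\beta g)\mapsto\beta f(0)$ is differentiable for $\beta<\infty$. The same holds for $(\kappa,g)\mapsto f(0)$ when $\beta=\infty$. A differentiable concave function is continuously differentiable. This proves (3).
\end{proof}

\section{Continuity of the condensate}
\label{sec:cont}

We prove Theorems~\ref{thm:T} and \ref{thm:GS} together. Let
\[
\hat s_k=|\Lambda|^{-1/2}\sum_xe^{ik\cdot x}s_x,\qquad E_k=\sum_{\mu=1}^\nu(1-\cos k^{(\mu)}).
\]
Goto and Koma \cite[Secs.~4 and 5]{GK} proved the following infrared bound by the method of \cite{DLS}. For all $\kappa\in\R$, $g>0$, $\beta\in(0,\infty]$, and all $k\ne0$ in the dual torus,
\begin{equation}
\label{IR}
\langle\hat s_k^\dagger\hat s_k\rangle_\beta^{(\Lambda)}\le I(k):=C\Big(\sqrt{\frac{|\kappa|}{gE_k}}+\frac1{\beta gE_k}\Big),
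\end{equation}
where $C$ depends only on $\nu$. In their notation, $\hat s_k=-2\tilde\rho_{k+Q}$. The function $I$ is integrable under the assumptions of either theorem.

Translations by two sites preserve $H$ up to a gauge transformation that moves the antiperiodic boundary. So every limit point of the states $\langle\cdots\rangle^{(\Lambda)}_\beta$ belongs to $\cE_2$. It is also particle-hole invariant. By Theorem~\ref{thm:class}, the only such state is
\[
\omega_0=\tfrac12(\omega_++\omega_-).
\]
Hence the finite-volume states converge to $\omega_0$. By (E3) and the same uniqueness, $\omega_0$ depends continuously on the parameters.

For even $\ell$, let $\Gamma_\ell$ be the average of $\omega_0(\sigma^2)$ over the $2^\nu$ translates of the cube $B$ by $\{0,1\}^\nu$. It is a continuous function of the parameters. Since $\omega_\pm$ are ergodic, $\Gamma_\ell\to M^2$ as $\ell\to\infty$.

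Let $\varphi_\ell(k)=\ell^{-\nu}\sum_{x\in B}e^{ik\cdot x}$. By Parseval's identity, the finite-volume version of $\Gamma_\ell$ equals
\[
4\big(m_{\rm LRO}^{(\Lambda)}\big)^2+\frac1{|\Lambda|}\sum_{k\ne0}|\varphi_\ell(k)|^2\langle\hat s_k^\dagger\hat s_k\rangle^{(\Lambda)}_\beta .
\]
By \eqref{IR}, every limit point $m_*$ of $m_{\rm LRO}^{(\Lambda)}$ satisfies
\begin{equation}
\label{sandwich}
0\le\Gamma_\ell-4m_*^2\le\int_{[-\pi,\pi]^\nu}|\varphi_\ell(k)|^2I(k)\frac{dk}{(2\pi)^\nu}.
\end{equation}
The right-hand side tends to zero as $\ell\to\infty$ by dominated convergence, locally uniformly in the parameters. Hence $4m_*^2=M^2$, which is \eqref{LROeq}.

Now \eqref{sandwich} exhibits $M^2$ as a locally uniform limit of the continuous functions $\Gamma_\ell$. So $m_s$ is continuous. Along a convergent sequence of parameters, every limit point of $\omega_+$ is therefore an equilibrium state with $r=M$. By Theorem~\ref{thm:class}, it is the state $\omega_+$ at the limiting parameters. The same holds for $\omega_-$. \qed

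\begin{proof}[Proof of Corollary~\ref{cor}]
The first statement follows from continuity and Theorem~\ref{thm:class}. The bound $g_c<\infty$ follows from \cite[Thm.~2.2]{GK} and \eqref{LROeq}. If $g_c>0$, then $g_c$ is a boundary point of the broken phase, and we are done.

Suppose that $g_c=0$. By concavity, $m_s=\inf_{m>0}[f(0)-f(m)]/m$, so $m_s$ is upper semicontinuous on $g\ge0$. At $g=0$,
\[
f(m)=-\frac12\int_{[-\pi,\pi]^\nu}\Big(m^2+4\kappa^2\sum_\mu\sin^2k^{(\mu)}\Big)^{1/2}\frac{dk}{(2\pi)^\nu},
\]
which gives $m_s=0$ for $\kappa\ne0$. So $m_s\to0$ as $g\searrow0$ in this case too.
\end{proof}

\appendix

\section{Estimates for the product formula}
\label{app}

We prove Lemma~\ref{lem:compare}. Constants may depend on $\ell$, $A$, $\Omega'$ and the parameters of the model, but not on $\varepsilon,N,n,L$. For an operator $D$, we write $\re D=(D+D^\dagger)/2$.

We begin with a general estimate. Let $D_1,\dots,D_k$ be operators, not necessarily self-adjoint. Assume that each is a sum of mutually commuting even terms, with bounded range, bounded norms, and a bounded number of terms per site. Put $D=\sum_iD_i$. Then, for $\delta\le1$,
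\begin{equation}
\label{product}
e^{-\delta D_1}\cdots e^{-\delta D_k}=e^{-\delta D}X,\qquad\|X^{\pm1}\|\le e^{C\delta^2|\Lambda|}.
\end{equation}
To see this, let $U_i(u)=e^{-uD_{i+1}}\cdots e^{-uD_k}$ and $X(u)=e^{uD}U_0(u)$. Differentiation gives
\[
X^{-1}X'=\sum_{i=1}^k\big(U_0^{-1}D_iU_0-U_i^{-1}D_iU_i\big).
\]
Since the terms of each $D_j$ commute, conjugation by $e^{uD_j}$ enlarges the support of a local operator by a bounded amount. It changes the operator by $O(u)$ in norm. Hence $\|X^{-1}X'\|\le Cu|\Lambda|$, and \eqref{product} follows from Gronwall's inequality.

\emph{Lower bound.} The product \eqref{Trotter} is palindromic, so $\cT=UU^\dagger$, where $U$ is its first half. By \eqref{product}, $U=e^{-\delta H/2}X$, and therefore
\[
e^{-C\delta^2|\Lambda|}e^{-\delta H}\le\cT\le e^{C\delta^2|\Lambda|}e^{-\delta H}.
\]
The logarithm is operator monotone, so $\|N\log\cT+TH\|\le C\delta|\Lambda|$. For self-adjoint matrices, Araki's inequality \cite{Ar} gives $\tr(e^{D}e^{D'})^n\ge\tr e^{n(D+D')}$. Hence, for real $t$,
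\[
Z(W(t))\ge e^{-Cn\delta|\Lambda|}\tr e^{-nTH+n\varepsilon\cW}.
\]
Since $|\Lambda|=b^\nu N_{\rm c}$, this gives $\Phi(t)\ge F_\Lambda(W(t))-C\delta b^\nu/\varepsilon$.

\emph{Upper bound.} Let $u_i=\varepsilon(N-i)/N$. Then
\[
e^{\varepsilon\cW}\cT^N=Y_1\cdots Y_N,\qquad Y_i=e^{\varepsilon\cW/N}e^{u_i\cW}\cT e^{-u_i\cW}.
\]
The translates of $W$ have disjoint supports. So each $Y_i$ is a product to which \eqref{product} applies, with the total generator
\[
D^{(i)}=e^{u_i\cW}He^{-u_i\cW}-\frac\varepsilon T\cW=H+u_i[\cW,H]-\frac\varepsilon T\cW+O(\varepsilon^2N_{\rm c}).
\]
The Lie--Trotter formula and H\"older's inequality give $\|e^{D}\|_p\le\|e^{\re D}\|_p$ for the Schatten norms. We use this with $p=nN$, and apply H\"older's inequality once more to get
\[
|Z(W(t))|\le\prod_{i=1}^N\|Y_i\|_{nN}^n\le e^{Cn\delta|\Lambda|}\max_i\tr e^{-nT\re D^{(i)}}.
\]
For all $t\in\Omega'$,
\[
\|\re D^{(i)}-H\|\le\varepsilon N_{\rm c}\big(\|[H,W(t)]\|+\|W(t)\|/T+C\varepsilon\big),
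\]
which proves the first bound of the lemma. For real $t$, the commutator $[\cW,H]$ is anti-self-adjoint. Then $\re D^{(i)}=H-\varepsilon\cW/T+O(\varepsilon^2N_{\rm c})$, and so $\Phi(t)\le F_\Lambda(W(t))+\eta$. \qed

\end{document}
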